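\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wDelta}{\widehat{\Delta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ideal}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\reg}{reg}

\title{The $2r+1$ Conjecture for Generic Triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schenck and Stiller conjectured that Schumaker's lower bound is the dimension of the space of $C^r$ splines of degree at most $d$ on a planar triangulation whenever $d\ge 2r+1$. This is now known to fail for special vertex positions. We prove that it holds for generic triangulations, for every $r$. The case $r=1$ is Billera's solution of Strang's conjecture for cubics. The outer boundary may be held fixed in an arbitrary position, the domain may have holes, and the order of smoothness may vary from edge to edge. The proof dualizes the spline complex by apolarity and contracts edges after truncating the dual complex. The bound $2r+1$ cannot be replaced by $2r$.
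\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a triangulation of a polygonal region in $\R^2$, and let $C^r_d(\Delta)$ be the space of $C^r$ functions whose restriction to each triangle is a polynomial of degree at most $d$. These spaces are basic to finite elements and surface fitting, where one wants $d$ as small as possible relative to $r$. This is also the range in which their dimension is hardest to find. When $\Delta$ is a disk and $d\ge r$, Schumaker~\cite{Schumaker} showed that $\dim C^r_d(\Delta)$ is at least
\begin{multline}\label{eqn:LB}
\mathrm{LB}(\Delta,r,d)=\binom{d+2}{2}+f^0_1\binom{d-r+1}{2}-f^0_0\left(\binom{d+2}{2}-\binom{r+2}{2}\right)\\
+\sum_{v}\sum_{j=1}^{d-r}\max\{r+1+j-jn_v,0\}.
\end{multline}
Here $f^0_1$ and $f^0_0$ count interior edges and vertices, $v$ runs over the interior vertices, and $n_v$ is the number of distinct slopes at $v$.

Equality holds for $d\ge 4r+1$ by Alfeld-Schumaker~\cite{AS4r} and for $d\ge 3r+2$ by Hong~\cite{Hong}. For $d=3r+1$ it was proved for generic $\Delta$ in~\cite{AS3r}, and Wu and Deng recently removed the genericity assumption~\cite{WDLandscape,WDUniversal}. The `$2r+1$ conjecture' of Schenck and Stiller~\cite{CohVan} predicts equality for all $d\ge 2r+1$. Yuan and Stillman~\cite{YS} found a counterexample with $r=2$, and Schenck, Stillman and Yuan~\cite{SSY} showed that no bound of the form $2r+c$ works for all triangulations. Counterexamples for $C^1$ cubics appear in~\cite{WDCubic,Potu}, and Zheng, Deng and Wu~\cite{ZDW} show that the dimension in degree $2r+1$ depends on global geometry for every $r\ge 1$.

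All these examples have their vertices in special position, so they leave open the generic form of the conjecture. For $r=1$ this is Strang's conjecture for cubics. Billera proved it in~\cite{Homology}, together with the quadratic case, by introducing homological methods and using Whiteley's technique of vertex splitting~\cite{WhiteleyM,WhiteleyComb}. Wu and Deng~\cite{WDLandscape} settled $r=2$. For $r\ge 3$ the best range in the literature that covers all generic triangulations is $d\ge 3r+1$.

We prove the generic conjecture for all $r$. Theorem~\ref{thm:Main} and Corollary~\ref{cor:Dimension} show that
\[
\dim C^r_d(\Delta)=\mathrm{LB}(\Delta,r,d)\qquad\mbox{for all } d\ge 2r+1
\]
if the interior vertices of the disk $\Delta$ are generic. Nothing is assumed about the boundary vertices. Thus every triangulation of a polygon attains Schumaker's bound in these degrees after an arbitrarily small perturbation which leaves the polygon unchanged. Theorem~\ref{thm:Main} also covers mixed smoothness and regions with holes. It is a vanishing theorem for the module $H_2(\cR/\cJ)$ which, as DiPasquale shows in~\cite[\S 9]{AssPrimes}, also governs the fourth coefficient of the Hilbert polynomial of tetrahedral splines.

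In Section~\ref{sec:Complex} we use apolarity to turn the problem into one about plane curves, one for each vertex, which agree to high order at points indexed by the edges. The difficulty with Whiteley's method here is that contracting an edge creates spurious solutions in the limit. In Section~\ref{sec:Marked} we truncate the problem at order roughly $d/3$ and single out \textit{marked} vertices, at which a slightly stronger condition holds. The key fact, Lemma~\ref{lem:Contract}, is that a marked vertex can be contracted without loss, and that doing so marks its two neighbors on the boundary. This drives an induction which we carry out in Section~\ref{sec:Contract}. In Section~\ref{sec:Generic} we obtain the first marks by shrinking the boundary of $\Delta$ to a point, and finish the proof.

Section~\ref{sec:Examples} describes the limits of the theorem. The bound $2r+1$ is best possible for $r=2$ and $r=3$. For larger $r$ we do not determine the exact generic threshold, but we show that it is at least $\frac{227}{120}r-O(1)$.

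\section{The Spline Complex and its Dual}\label{sec:Complex}

Throughout, $\Delta\subset\R^2$ is a triangulation of a connected polygonal region which is a manifold with boundary. One component of $\partial\Delta$, the \textit{outer boundary}, encloses the region, and the others bound holes. We write $\Delta_i$ and $\Delta^0_i$ for the sets of $i$-faces and interior $i$-faces. A property holds for \textit{generic} values of some parameters if it holds outside the zero set of a nonzero polynomial in them.

We follow the notation of~\cite{AssPrimes}. Assign a smoothness parameter $\alpha(\tau)\ge 0$ to each $\tau\in\Delta^0_1$, and let $C^\alpha_d(\Delta)$ be the space of piecewise polynomials of degree at most $d$ which are $C^{\alpha(\tau)}$ across each $\tau$. Set $S=\R[x_0,x_1,x_2]$, let $l_\tau\in S_1$ vanish on the cone over $\tau$, and put
\[
J(\tau)=\ideal{l_\tau^{\alpha(\tau)+1}},\qquad J(v)=\sum_{\tau\ni v}J(\tau).
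\]
The spline complex $\cR/\cJ=\cR/\cJ[\wDelta,\partial\wDelta]$ of Billera and Schenck-Stillman~\cite{Homology,LCoho} is
\[
\bigoplus_{\sigma\in\Delta_2}S\longrightarrow\bigoplus_{\tau\in\Delta^0_1}S/J(\tau)\longrightarrow\bigoplus_{v\in\Delta^0_0}S/J(v),
\]
in homological degrees $3,2,1$. It is the quotient of the chain complex $\cR$ of $(\Delta,\partial\Delta)$, with coefficients in $S$, by the subcomplex $\cJ$ of ideals. Its top homology is the spline module $C^\alpha(\wDelta)$, whose degree $d$ part is isomorphic to $C^\alpha_d(\Delta)$~\cite[Theorem~2.6]{DimSeries}. Since $H_1(\cR)=0$, also $H_1(\cR/\cJ)=0$. Hence
\begin{equation}\label{eqn:Euler}
\dim C^\alpha_d(\Delta)=\chi(\cR/\cJ,d)+\dim H_2(\cR/\cJ)_d,
\end{equation}
where
\[
\chi(\cR/\cJ,d)=|\Delta_2|\dim S_d-\sum_{\tau\in\Delta^0_1}\dim (S/J(\tau))_d+\sum_{v\in\Delta^0_0}\dim (S/J(v))_d.
\]
The terms of $\chi$ are computed for arbitrary $\alpha$ by Geramita and Schenck~\cite{FatPoints}. If $\alpha\equiv r\le d$, then
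\[
\dim (S/J(v))_d=\binom{r+2}{2}+\sum_{j=1}^{d-r}\max\{r+1+j-jn_v,0\}.
\]
So if $\Delta$ has $h$ holes, Euler's formula gives $\chi(\cR/\cJ,d)=\mathrm{LB}(\Delta,r,d)-h\binom{d+2}{2}$.

\begin{thm}\label{thm:Main}
Let $r\ge 0$, and hold the vertices on the outer boundary of $\Delta$ fixed. For generic positions of the remaining vertices,
\[
H_2(\cR/\cJ)_d=0
\]
for all $d\ge 2r+1$ and all smoothness parameters with $0\le\alpha(\tau)\le r$.
\end{thm}

The proof is completed in Section~\ref{sec:Generic}. We first reduce to a single degree.

\begin{lem}\label{lem:Generation}
If $\alpha(\tau)\le r$ for all $\tau$, then $H_2(\cR/\cJ)$ is generated in degrees at most $r+1$. In particular, if it vanishes in some degree $d\ge r+1$, it vanishes in all larger degrees.
\end{lem}
\begin{proof}
There is an exact sequence $H_2(\cR)\to H_2(\cR/\cJ)\to H_1(\cJ)\to 0$. The first module is generated in degree zero, and $H_1(\cJ)$ is a quotient of $\bigoplus_v J(v)$.
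\end{proof}

Next we dualize, using the correspondence between powers of linear forms and fat points~\cite{EI}. It was applied to the ideals $J(v)$ in~\cite{FatPoints}, and the dual configuration of points and lines below is used by DiPasquale and Villamizar in~\cite{DV}.

Let $R=\R[x,y,z]$ act on $S$, with $x,y,z$ acting as $\partial/\partial x_0,\partial/\partial x_1,\partial/\partial x_2$. This identifies $R_d$ with the dual of $S_d$. For a vertex $v=(v_1,v_2)$ and an edge $\tau=uv$ set
\[
L_v=x+v_1y+v_2z,\qquad I_{uv}=\ideal{L_u,L_v}.
\]
Both $L_u$ and $L_v$ annihilate $l_\tau$. Extend them to a basis of $R_1$ and compare monomials in this basis and in the dual basis. For $d>\alpha(\tau)$ this shows that the annihilator of $J(\tau)_d$ is
\begin{equation}\label{eqn:Apolarity}
(I_{uv}^{m_{uv}})_d,\qquad\mbox{where } m_{uv}=d-\alpha(\tau).
\end{equation}

\begin{defn}\label{def:Admissible}
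A family $(F_v)_{v\in\Delta_0}$ of forms in $R_d$ is \textit{admissible} if it is zero on the outer boundary, is constant along the boundary of each hole, and satisfies $F_u-F_v\in I_{uv}^{m_{uv}}$ for every interior edge $uv$.
\end{defn}

Let $\overline{\Delta}$ be the abstract triangulated disk obtained from $\Delta$ by coning off the boundary of each hole with a new vertex.

\begin{lem}\label{lem:Dual}
Let $d>\max\alpha$. Then $H_2(\cR/\cJ)_d=0$ if and only if every admissible family vanishes on $\partial\Delta$ and satisfies $F_u,F_v\in I_{uv}^{m_{uv}}$ for every interior edge $uv$.
\end{lem}
\begin{proof}
By~\eqref{eqn:Apolarity}, the dual of $(\cR/\cJ)_d$ is the subcomplex
\[
\bigoplus_{v\in\Delta^0_0}\ \bigcap_{uv\in\Delta^0_1}(I_{uv}^{m_{uv}})_d\longrightarrow\bigoplus_{uv\in\Delta^0_1}(I_{uv}^{m_{uv}})_d\longrightarrow\bigoplus_{\sigma\in\Delta_2}R_d
\]
of the cochain complex of $(\Delta,\partial\Delta)$ with coefficients in $R_d$. A cocycle in the middle term extends by zero to a $1$-cocycle of $(\overline{\Delta},\partial\overline{\Delta})$. This pair has $H^0=H^1=0$, so the cocycle is $(F_u-F_v)_{uv}$ for a unique admissible family $F$. Conversely, every admissible family gives a cocycle. The cocycle is a coboundary in the subcomplex exactly when $F$ lies in its first term.
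\end{proof}

\section{Marked Disks}\label{sec:Marked}

From here until the end of the proof of Theorem~\ref{thm:Main}, we fix
\[
m=r+1,\qquad d=2r+1=2m-1,\qquad \mu=\lceil 2m/3\rceil,
\]
and set $k_t=\min\{\mu,m-t\}$ for $0\le t<\mu$. Since $2m\le 3\mu\le 2m+2$, we have
\begin{equation}\label{eqn:Numerics}
m/2\le\mu\le m,\qquad d<3\mu,\qquad 3t<2m\ \mbox{ and }\ 2k_t\ge\mu\quad(0\le t<\mu).
\end{equation}
From now on the $L_v$ may be arbitrary linear forms, with $L_u,L_v$ independent whenever we refer to the pair $uv$.

\begin{defn}\label{def:Truncation}
Set
\[
A_v=(R/\ideal{L_v^\mu})_d,\qquad W_{uv}=\ideal{L_u^\mu,L_v^\mu}+I_{uv}^m.
\]
Thus $W_{uv}$ is generated by $L_v^\mu$ and the products $L_v^tL_u^{k_t}$ for $0\le t<\mu$.

If $F$ is a nonzero element of $A_v$ or $R_d$, write $F=L_v^tG$ with $t$ maximal. We call $t=\ord_vF$ the \textit{order} of $F$. The \textit{initial form} $\ini_vF$ is the class of $G$ in $R/\ideal{L_v}$, a nonzero binary form of degree $d-t$. The order of $0$ is $\mu$ in $A_v$ and $\infty$ in $R_d$.
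\end{defn}

It makes sense to ask whether an element of $A_v$ lies in an ideal containing $L_v^\mu$. We will constantly use the following observation, which is the basic step of the Horace method~\cite{Horace}. Suppose $F\ne0$ has order $t$ and lies in an ideal $\mathfrak a$ generated by monomials in $L_u$ and $L_v$. Then
\begin{equation}\label{eqn:Initial}
L_u^k\mbox{ divides }\ini_vF,\quad\mbox{where $k$ is least such that }L_v^tL_u^k\in\mathfrak a.
\end{equation}
To see this, expand $F$ in a coordinate system containing $L_u$ and $L_v$.

\begin{lem}\label{lem:Rows}
Let $L_1,\ldots,L_n$ be linear forms which are pairwise independent modulo $L_v$, and let $c_0\ge\cdots\ge c_{\mu-1}\ge0$. Let $B\subset R$ be the subring generated by two linear forms which together with $L_v$ span $R_1$. The elements of $A_v$ lying in all the ideals $\ideal{L_v^\mu}+\ideal{L_v^tL_i^{c_t}\mid t<\mu}$, $i=1,\ldots,n$, form the subspace
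\[
\bigoplus_{t<\mu}L_v^t(L_1\cdots L_n)^{c_t}B_{d-t-nc_t}.
\]
\end{lem}
\begin{proof}
The summands lie in all the ideals, and the sum is direct since nonzero elements of the $t$th summand have order $t$. If $F\ne0$ has order $t$ and lies in all the ideals, then $(L_1\cdots L_n)^{c_t}$ divides $\ini_vF$ by~\eqref{eqn:Initial}. So subtracting an element of the $t$th summand raises the order of $F$, and we repeat.
\end{proof}

If $L_{u_1},L_{u_2},L_{u_3}$ are pairwise independent modulo $L_v$, let $T_v(u_1,u_2,u_3)\subset A_v$ be the space of elements lying in $W_{u_1v}\cap W_{u_2v}\cap W_{u_3v}$. By Lemma~\ref{lem:Rows}, its dimension is a number $\theta$ depending only on $r$.

\begin{lem}\label{lem:Three}
A nonzero $F\in T_v(u_1,u_2,u_3)$ of order $t$ satisfies $k_t=m-t$ and $t>m/2$. Moreover $F\notin\ideal{L_{u_1}^\mu,L_v^\mu}$.
\end{lem}
\begin{proof}
By~\eqref{eqn:Initial}, $3k_t\le d-t<3\mu$. Hence $k_t=m-t$ and $2t\ge m+1$. If $F\in\ideal{L_{u_1}^\mu,L_v^\mu}$, then $\mu+2(m-t)\le d-t$, which contradicts $t<\mu$.
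\end{proof}

\begin{defn}\label{def:Marked}
A \textit{marked disk} $(D,U)$ is an abstract triangulated disk $D$ together with a nonempty set $U$ of boundary vertices, which we call \textit{marked}. We adjoin an \textit{apex} $a$, regarded as a neighbor of every boundary vertex of $D$, and set $L_a=x$. A vertex of $D$ is \textit{loose} if it is unmarked and has exactly three neighbors, counting $a$. The number of loose vertices is $\ell(D,U)$.

A \textit{placement} is a choice of linear forms $L_v$, $v\in D_0$, so that any three of the forms indexed by $D_0\cup\{a\}$ are independent. Given a placement, $M(D,U)$ is the space of families $(F_v)\in\bigoplus_{v\in D_0}A_v$ satisfying
\begin{enumerate}
\item[(M1)] $F_u-F_v\in W_{uv}$ for every edge $uv$ of $D$,
\item[(M2)] $F_v\in W_{av}$ for every boundary vertex $v$,
\item[(M3)] $F_v\in\ideal{x^\mu,L_v^\mu}$ for every $v\in U$.
\end{enumerate}
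\end{defn}

\begin{exm}
If $r=3$, then $m=4$, $d=7$ and $\mu=3$. Each $A_v$ has dimension $21$, and each instance of (M1) or (M2) imposes $8$ conditions. A mark imposes one more, since it excludes the monomial $x^2L_v^2$. If $r=2$, then $W_{uv}=\ideal{L_u^2,L_v^2}$ and marks impose nothing. In general a mark adds $\binom{2\mu-m}{2}$ conditions to (M2).
\end{exm}

For a loose vertex $v$, write $T_v$ for the space $T_v(u_1,u_2,u_3)$ formed from its three neighbors. We call a family \textit{trivial} if it has the form
\begin{equation}\label{eqn:Trivial}
F_v=P+E_v,\qquad P\in x^\mu R_{d-\mu},
\end{equation}
where $E_v\in T_v$ if $v$ is loose and $E_v=0$ otherwise. Trivial families lie in $M(D,U)$.

The expression~\eqref{eqn:Trivial} is unique. Indeed, if all $F_v$ vanish, then by Lemma~\ref{lem:Three} the form $P$ is divisible by the $\lceil m/2\rceil$th powers of $x$ and of at least three forms $L_v$. Since $d<2m$, this forces $P=0$. So the trivial families form a space of dimension $\dim R_{d-\mu}+\theta\,\ell(D,U)$.

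We call a placement \textit{rigid} if every element of $M(D,U)$ is trivial, or equivalently if
\begin{equation}\label{eqn:Rigid}
\dim M(D,U)\le\dim R_{d-\mu}+\theta\,\ell(D,U).
\end{equation}
The spaces $A_v$, $(R/W_{uv})_d$ and $(R/\ideal{x^\mu,L_v^\mu})_d$ have constant dimension as the placement varies. Thus $M(D,U)$ is the kernel of a map of vector bundles, and rigidity is a Zariski open condition. In particular, if one placement is rigid then so is a generic one.

\begin{thm}\label{thm:Rigid}
A generic placement of any marked disk is rigid.
\end{thm}

\section{Contraction and Gluing}\label{sec:Contract}

In this section we prove Theorem~\ref{thm:Rigid}. We need three local lemmas, which treat a triangle, a chord, and a contraction.

\begin{lem}\label{lem:Triangle}
If $D$ is a single triangle, every placement of $(D,U)$ is rigid.
\end{lem}
\begin{proof}
Let the vertices be $u,v,w$, with $v\in U$, and let $F\in M(D,U)$. By (M3) we may subtract an element of $x^\mu R_{d-\mu}$ and assume $F_v=0$. Then $F_u\in W_{au}\cap W_{vu}$ and $F_w\in W_{aw}\cap W_{vw}$.

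Set $n=d+1-2\mu$. By~\eqref{eqn:Numerics}, $0\le n\le\mu\le m$, so $W_{uw}\subset I_{uw}^n$. Since $I_{uw}^n$ is primary when $n>0$ and $xL_v\notin I_{uw}$, multiplication by $(xL_v)^\mu$ is an injection
\[
R_{n-1}\longrightarrow (R/I_{uw}^n)_d.
\]
Both sides have dimension $\binom{n+1}{2}$. So after subtracting a multiple of $(xL_v)^\mu$, which preserves $F_v=0$, we may also assume $F_u,F_w\in I_{uw}^n$.

Let $t=\ord_uF_u$ and $t'=\ord_wF_w$, say with $t\le t'$. Suppose $t+t'<m$. Then $t<m/2\le\mu$, so $F_u\ne0$. Also $t'\le k_t$ and $F_u\in W_{uw}+\ideal{L_w^{t'}}$. By~\eqref{eqn:Initial}, $\ini_uF_u$ is divisible by $(xL_v)^{k_t}L_w^{\max\{n-t,t'\}}$, so
\[
d-t\ge 2k_t+\max\{n-t,t'\}.
\]
If $k_t=\mu$, the right side is at least $2\mu+n-t=d+1-t$. If $k_t=m-t$, it is at least $2(m-t)+t=d+1-t$. This contradiction shows that $t+t'\ge m$. Intersecting monomial ideals, we get
\[
F_u\in\ideal{L_u^t}\cap(W_{uw}+\ideal{L_w^{t'}})\subset W_{uw},
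\]
and hence $F_w\in W_{uw}$ as well. Thus $F_u\in T_u(a,v,w)$ and $F_w\in T_w(a,v,u)$. If $u$ or $w$ is marked, the corresponding element vanishes by Lemma~\ref{lem:Three}. So $F$ is trivial.
\end{proof}

\begin{lem}\label{lem:Glue}
Let $L_a=x$ and let $L_v,L_w,L_{w_1},L_{w_2}$ be generic. Suppose that $E_i\in T_w(a,v,w_i)$ for $i=1,2$, that $P\in R_d$ is divisible by $(xL_v)^\mu$, and that $P=E_1-E_2$ in $A_w$. Then $E_1=E_2=0$ and $P=0$.
\end{lem}
\begin{proof}
It is enough to prove $E_1=E_2=0$, since then $(xL_vL_w)^\mu$ divides $P$, and $d<3\mu$. So we must show that the difference map
\[
T_w(a,v,w_1)\oplus T_w(a,v,w_2)\longrightarrow (R/\ideal{L_w^\mu,(xL_v)^\mu})_d
\]
is injective. This is an open condition, so one example suffices. Write $L_i=L_{w_i}$, and choose the forms so that $x\equiv L_1-L_2$ and $L_v\equiv L_1-2L_2$ modulo $L_w$.

Suppose $E_1,E_2$ are not both zero, and let $t<\mu$ be the smaller of their orders. By Lemma~\ref{lem:Three}, $k:=k_t=m-t$. Modulo $L_w$ we have
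\[
E_i/L_w^t\equiv (xL_vL_i)^kq_i,
\]
where $q_1,q_2$ are forms in $L_1,L_2$ of degree $e=d-t-3k=2t-m-1$, not both zero. Now $L_w^t$ divides $P$, and $(xL_v)^\mu$ divides $P/L_w^t$. Therefore
\[
\phi=L_1^kq_1-L_2^kq_2\quad\mbox{is divisible by}\quad (L_1-L_2)^{\mu-k}(L_1-2L_2)^{\mu-k}.
\]
Since $3t<2m$ we have $e<k$, so $\phi\ne0$. As a polynomial in $L_1/L_2$, it has at most $2(e+1)$ terms. By Descartes' rule of signs it has fewer than $2(e+1)$ positive roots, counted with multiplicity. But it has at least $2(\mu-k)$ of them, and $\mu-k=\mu+t-m>2t-m=e+1$. This is a contradiction.
\end{proof}

For the contraction, set
\[
L_a=x,\qquad L_{u_1}=y,\qquad L_{u_2}=z,\qquad L_v=x-\eps(y+z).
\]
Identify $A_v,A_{u_1},A_{u_2}$ with the spans of the monomials of degree $d$ in which the exponent of $x,y,z$, respectively, is less than $\mu$. For $A_v$ this is possible because $L_v^\mu$ is monic in $x$. These three spaces do not depend on $\eps$. For $\eps\ne0$, let $N_\eps$ be the space of triples $(F_v,F_1,F_2)\in A_v\oplus A_{u_1}\oplus A_{u_2}$ with
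\[
F_v\in\ideal{x^\mu,L_v^\mu},\qquad F_i\in W_{au_i},\qquad F_v-F_i\in W_{vu_i}\qquad(i=1,2).
\]

\begin{lem}\label{lem:Contract}
If $(F_v,F_1,F_2)$ is a limit of elements of $N_\eps$ along a sequence $\eps\to0$, then $F_v=0$, and $x^\mu$ divides $F_1$ and $F_2$.
\end{lem}
\begin{proof}
We first show that an element of $N_1$ with $\deg_xF_1,\deg_xF_2<\mu$ is zero. Write $F_v\equiv x^\mu H$ modulo $L_v^\mu$, with $H\in R_{d-\mu}$. Reducing $H$ modulo $L_v^\mu$, we may assume $\deg_xH<\mu$. If $H\ne0$, let $y^b$ and $z^c$ be the largest powers of $y$ and $z$ dividing $H$. Set
\[
\Phi_i=x^\mu H-F_i\in W_{au_i}\cap W_{vu_i}.
\]
The forms $x^\mu H$ and $F_i$ have no monomial in common.

Suppose $\Phi_1$ is nonzero in $A_{u_1}$, of order $t$. By~\eqref{eqn:Initial}, the coefficient of $y^t$ in $\Phi_1$ is divisible by $x^{k_t}(x-z)^{k_t}$. Its degree in $x$ is therefore at least $2k_t\ge\mu$, so its top term comes from $x^\mu H$. Hence $H\ne0$ and $t=b$. Every monomial of $H$ has $x$-degree at most $\min\{\mu-1,d-\mu-b-c\}$, so
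\[
2k_b\le\min\{2\mu-1,\ 2m-1-b-c\}.
\]
This forces $k_b=m-b$, and then $b>c$. We have shown that
\begin{equation}\label{eqn:Asymmetry}
\Phi_1\ne0\mbox{ in }A_{u_1}\quad\Longrightarrow\quad H\ne0\mbox{ and }b>c,
\end{equation}
and the symmetric statement holds for $\Phi_2$.

If $H\ne0$, we may assume by symmetry that $b\le c$. Then $y^\mu$ divides $\Phi_1$ by~\eqref{eqn:Asymmetry}, so it divides $H$. Thus $2\mu\le b+c\le d-\mu$, contradicting~\eqref{eqn:Numerics}. So $H=0$ and $F_v=0$. Now~\eqref{eqn:Asymmetry} and its symmetric version give $F_1=F_2=0$, as claimed.

Call a coefficient of a triple \textit{low} if its monomial has $x$-degree less than $\mu$, and \textit{high} otherwise. All coefficients of $F_v$ are low. By what we just proved, an element of $N_1$ is determined by its high coefficients. So on $N_1$ each low coefficient $\gamma$ is a fixed linear combination $\sum_s\lambda_s\gamma_s$ of high ones. The substitution $x\mapsto\eps x$ carries $N_\eps$ onto $N_1$, and multiplies coefficients of $x$-degree $i$ by $\eps^i$. Hence on $N_\eps$,
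\[
\gamma=\sum_s\lambda_s\eps^{j_s-i}\gamma_s,
\]
where $i<\mu\le j_s$ are the $x$-degrees belonging to $\gamma$ and $\gamma_s$. Letting $\eps\to0$, we see that all low coefficients of the limit vanish.
\end{proof}

The induction below either cuts along a chord or deletes a boundary vertex, like Thomassen's proof that planar graphs are $5$-choosable~\cite{Thomassen}. The passage to the limit is as in Whiteley's vertex splitting~\cite{WhiteleyM,WhiteleyComb}.

\begin{proof}[Proof of Theorem~\ref{thm:Rigid}]
We induct on the number of vertices. By Lemma~\ref{lem:Triangle} we may assume that $D$ is not a triangle. Choose $v\in U$.

Suppose first that an interior edge joins $v$ to another boundary vertex $w$. It cuts $D$ into smaller disks $D^1,D^2$. We mark $D^i$ by the set $U^i$ of vertices of $U$ lying in it, which contains $v$. Let $w_i\ne v$ be the other neighbor of $w$ along $\partial D^i$. A generic placement of $D$ is rigid on both pieces and satisfies Lemma~\ref{lem:Glue}.

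Let $F\in M(D,U)$. Its restriction to $D^i$ lies in $M(D^i,U^i)$, so it has the form $F_u=P_i+E^i_u$ as in~\eqref{eqn:Trivial}. Since $v$ is marked, $P_1=P_2$ in $A_v$, so $(xL_v)^\mu$ divides $P_2-P_1$. In $A_w$ we have $P_2-P_1=E^1_w-E^2_w$, with $E^i_w\in T_w(a,v,w_i)$. By Lemma~\ref{lem:Glue}, $P_1=P_2$ and $E^1_w=E^2_w=0$. A loose vertex of $D^i$ other than $w$ is loose in $D$, with the same neighbors. Hence $F$ is trivial.

Now suppose there is no such edge. The link of $v$ in $D$ is then a path between two boundary vertices $u_1,u_2$ whose inner vertices are interior. Deleting $v$ leaves a triangulated disk $D'$ with this path on its boundary. Set
\[
U'=(U\setminus\{v\})\cup\{u_1,u_2\}.
\]
The inner vertices of the path lose the neighbor $v$ and gain the neighbor $a$. So every loose vertex of $(D',U')$ is loose in $(D,U)$, and $\ell(D',U')\le\ell(D,U)$.

Take a rigid placement of $(D',U')$, and use $x$, $y=L_{u_1}$, $z=L_{u_2}$ as coordinates. After rescaling $L_{u_1}$, we may assume that no $L_u$ is proportional to $y+z$ modulo $x$. Then $L_v=x-\eps(y+z)$ extends the placement to $D$ for all small $\eps\ne0$. Let $M_\eps$ be the resulting space $M(D,U)$. With $A_v$ identified as above, all $M_\eps$ lie in one vector space. Choose a sequence $\eps\to0$ along which the $M_\eps$ have constant dimension and converge in the Grassmannian, say to $M_0$.

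Let $F\in M_0$. By Lemma~\ref{lem:Contract}, $F_v=0$ and (M3) holds at $u_1$ and $u_2$. If $u$ is an inner vertex of the path, then $(W_{vu})_d$ converges to $(W_{au})_d$, so the condition $F_u-F_v\in W_{vu}$ becomes (M2) at $u$. The remaining conditions defining $M(D',U')$ hold on every $M_\eps$ and do not involve $\eps$. Thus $M_0$ embeds in $M(D',U')$. Along our sequence,
\[
\dim M_\eps\le\dim M(D',U')\le\dim R_{d-\mu}+\theta\,\ell(D,U),
\]
which is~\eqref{eqn:Rigid}.
\end{proof}

\section{The Generic Dimension of Planar Splines}\label{sec:Generic}

To apply Theorem~\ref{thm:Rigid} we need marked vertices. They appear when the boundary shrinks to a point, because two fat points then collide at each vertex with two neighbors on the boundary. The shrinking is a linear change of coordinates, which is why the boundary does not have to be generic.

\begin{prop}\label{prop:Order}
Let $K$ be an abstract triangulated disk. For each boundary vertex $g$ fix $L_g=x+\lambda_g$, where the $\lambda_g\in\R[y,z]_1$ are distinct. Choose generic forms $L_v$ for the interior vertices. Suppose the forms $F_v\in R_d$, $v\in K_0$, vanish on $\partial K$ and satisfy $F_u-F_v\in I_{uv}^m$ for every edge $uv$. Then $\ord_vF_v\ge m/2$ for all $v$.
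\end{prop}
\begin{proof}
By genericity, any three of the linear forms are independent, provided one of them belongs to an interior vertex. Let $\Gamma$ be the graph induced on the interior vertices of $K$. Every vertex of $\Gamma$ is isolated, lies on an edge contained in no cycle, or lies in a $2$-connected block with at least three vertices. We treat these cases in turn.

An isolated vertex $v$ has at least three neighbors on $\partial K$. If $t=\ord_vF_v<m$, then $3(m-t)\le d-t$ by~\eqref{eqn:Initial}, so $t>m/2$.

If an edge $uv$ of $\Gamma$ lies in no cycle, then the third vertices $g,g'$ of the two triangles on $uv$ lie on $\partial K$. Say $t=\ord_uF_u\le\ord_vF_v$. If $t<m/2$, then $\ini_uF_u$ is divisible by $(L_gL_{g'})^{m-t}L_v^t$. This has degree $2m-t>d-t$, a contradiction.

Now consider a $2$-connected block of $\Gamma$, and draw $K$ in the plane. The outer cycle of the block bounds a triangulated disk $D\subset K$ which contains the block and misses $\partial K$. For an edge $e$ of $\partial D$, let $g(e)$ be the third vertex of the triangle on $e$ outside $D$. Then $g(e)\in\partial K$. Otherwise the edges of this triangle would belong to the block, and the triangle would lie in $D$. Moreover $g(e)$ is not constant along $\partial D$, since the link of a boundary vertex of $K$ contains no cycle. So the set $U$ of vertices of $\partial D$ at which $g(e)$ changes has at least two elements. We regard $(D,U)$ as a marked disk.

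Given a placement of $(D,U)$ and $\eps\ne0$, put $L_g(\eps)=x+\eps\lambda_g$. Let $V_\eps\subset\bigoplus_{u\in D_0}A_u$ be the space of families satisfying (M1) and
\begin{equation}\label{eqn:Ground}
F_u\in\ideal{L_u^\mu}+\ideal{L_u,L_{g(e)}(\eps)}^m\qquad\mbox{for all edges $e\subset\partial D$ and all }u\in e.
\end{equation}
The family in the statement gives an element of $V_1$. A loose vertex $u$ is involved in exactly three of the conditions defining $V_1$. They come from three neighbors $u_1,u_2,u_3$ of $u$ in $K$. The families supported at $u$ with $F_u\in T_u(u_1,u_2,u_3)$ lie in $V_1$, because $k_t=m-t$ in each nonzero summand of Lemma~\ref{lem:Rows}. These families span a subspace of dimension $\theta\,\ell(D,U)$, and by Lemma~\ref{lem:Three} all components of its elements have order at least $m/2$. So it suffices to prove
\[
\dim V_1\le\theta\,\ell(D,U)
\]
for a generic placement. This is an open condition. The substitution $(y,z)\mapsto(y/\eps,z/\eps)$ carries $V_\eps$ to the space $V_1$ of another placement. So it is enough to prove the same bound for $V_\eps$, for one placement and one small $\eps\ne0$.

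Fix a generic placement, which is rigid by Theorem~\ref{thm:Rigid}. Let $V_0$ be the limit of the $V_\eps$ in a Grassmannian along some sequence $\eps\to0$, and let $F\in V_0$. Then $F$ satisfies (M1), and the limit of~\eqref{eqn:Ground} gives (M2). At a vertex $u\in U$, condition~\eqref{eqn:Ground} involves two distinct vertices $g,g'$. Since $x,\lambda_g-\lambda_{g'},L_u$ are independent, $L_g(\eps)$ and $L_{g'}(\eps)$ are independent modulo $L_u$ for small $\eps\ne0$. By Lemma~\ref{lem:Rows}, the $u$-components of elements of $V_\eps$ lie in
\[
\bigoplus_{t<\mu}L_u^t\bigl(L_g(\eps)L_{g'}(\eps)\bigr)^{m-t}B_{t-1}.
\]
This sum is still direct, and of the same dimension, at $\eps=0$. Hence
\begin{equation}\label{eqn:Collision}
F_u\in\ideal{L_u^\mu}+\ideal{L_u^tx^{2(m-t)}\mid t<\mu}\qquad\mbox{for all }u\in U.
\end{equation}
Since $2(m-t)\ge2k_t\ge\mu$, this implies (M3). Therefore $F\in M(D,U)$, and $F_u=P+E_u$ as in~\eqref{eqn:Trivial}.

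We claim that $P=0$. If not, write $P=x^iQ$ with $i\ge\mu$ and $x\nmid Q$. For $u\in U$ we have $E_u=0$, so $P$ lies in the ideal~\eqref{eqn:Collision}. This ideal contains $x^iL_u^t$ only if $t\ge\min\{\mu,m-i/2\}$. So modulo $x$, the form $Q$ is divisible by a power of $L_u$ with at least this exponent. Using two vertices of $U$ gives
\[
d-i\ge\min\{2\mu,\ 2m-i\}.
\]
This is impossible, since $d-i\le d-\mu<2\mu$ and $d<2m$. So $P=0$, and $\dim V_0\le\theta\,\ell(D,U)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
By Lemma~\ref{lem:Generation} it suffices to treat $d=2r+1$. Then $m_{uv}=d-\alpha(uv)\ge m$ for every interior edge. Apply Proposition~\ref{prop:Order} to $K=\overline{\Delta}$. Its conclusion is unaffected by rescaling the $L_v$. So it holds for generic positions of the vertices of $\Delta$ off the outer boundary, with a suitable choice of forms at the cone vertices. This genericity condition does not depend on $\alpha$.

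Let $F$ be an admissible family. Extend it to $\overline{\Delta}$ by giving each cone vertex the constant value of $F$ along its hole. By Proposition~\ref{prop:Order}, $s_v:=\ord_vF_v\ge m/2$ for all $v$. The value of $F$ along a hole is then divisible by $L_v^{\lceil m/2\rceil}$ for at least four vertices $v$, so it is zero. Thus $F$ vanishes on $\partial\Delta$.

Call an interior edge $uv$ \textit{bad} if $F_v\notin I_{uv}^{m_{uv}}$, or equivalently $F_u\notin I_{uv}^{m_{uv}}$. By Lemma~\ref{lem:Dual} we must show that there are no bad edges. The endpoints of a bad edge carry nonzero forms, so they are interior. They also satisfy $s_u+s_v<m_{uv}$, since otherwise
\[
F_v\in\ideal{L_v^{s_v}}\cap(I_{uv}^{m_{uv}}+\ideal{L_u^{s_u}})\subset I_{uv}^{m_{uv}}.
\]
Suppose there is a bad edge. Among all endpoints of bad edges, choose $v$ with $t=s_v$ smallest. We apply~\eqref{eqn:Initial} to each edge $uv$. If $uv$ is not bad, then $L_u$ has multiplicity at least $m_{uv}-t\ge m-t$ in $\ini_vF_v$. If $uv$ is bad, its multiplicity is at least
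\[
\min\{s_u,m_{uv}-t\}=s_u\ge t\ge m-t.
\]
There are at least three edges at $v$, and at least one is bad. Hence $d-t\ge t+2(m-t)=2m-t$, contradicting $d=2m-1$.
\end{proof}

We now let $d$ vary again.

\begin{cor}\label{cor:Dimension}
Let $\Delta$ be generic as in Theorem~\ref{thm:Main}, and let $0\le\alpha\le r$.
\begin{enumerate}
\item For $d\ge2r+1$ we have $\dim C^\alpha_d(\Delta)=\chi(\cR/\cJ,d)$. In particular, if $\Delta$ has $h$ holes, then
\[
\dim C^r_d(\Delta)=\mathrm{LB}(\Delta,r,d)-h\binom{d+2}{2},
\]
where $n_v$ in~\eqref{eqn:LB} is the valence of $v$.
\item The module $C^\alpha(\wDelta)$ has Castelnuovo-Mumford regularity at most $2r+2$. In particular, it is generated in degrees at most $2r+2$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from~\eqref{eqn:Euler}, since the edges at a generic interior vertex have distinct slopes.

For (2), note that $\reg S/J(\tau)\le r$. Also $\reg S/J(v)\le2r$, because $J(v)$ is extended from an ideal in two variables which contains two coprime forms of degree $r+1$. Let $Y\subset Z$ be the boundaries and cycles in the middle term of $\cR/\cJ$. The last map of $\cR/\cJ$ is surjective, so $\reg Z\le2r+1$. By Theorem~\ref{thm:Main}, $\reg Z/Y\le2r$, so $\reg Y\le2r+1$. Finally, $C^\alpha(\wDelta)$ is the kernel of the surjection $\bigoplus_{\sigma\in\Delta_2}S\to Y$.
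\end{proof}

\section{Examples}\label{sec:Examples}

We first show that $2r+1$ cannot be replaced by $2r$. For $r=2$, generic failure in degree four is already known~\cite{DV,WDLandscape}.

\begin{exm}\label{ex:Sharp}
Let $r\in\{2,3\}$ and $d=2r$. If $\Delta$ triangulates a triangle and has three boundary vertices, then $f^0_1=3f^0_0$. The second and third terms of~\eqref{eqn:LB} then cancel, leaving
\[
\mathrm{LB}(\Delta,r,2r)=\binom{2r+2}{2}+\sum_v\sum_{j=1}^r\max\{r+1+j-jn_v,0\}.
\]
Let $\Delta'$ be a triangle split into three around an interior vertex. Let $\Delta$ be obtained by subdividing each of the three triangles as a Schlegel diagram of the icosahedron. The double sum is positive for $\Delta'$. It is zero for generic $\Delta$, since all interior vertices of $\Delta$ have valence at least $5\ge r+2$. As $\Delta$ refines $\Delta'$,
\[
\dim C^r_{2r}(\Delta)\ge\dim C^r_{2r}(\Delta')>\binom{2r+2}{2}=\mathrm{LB}(\Delta,r,2r).
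\]
\end{exm}

\begin{exm}\label{ex:Stacked}
Start with a triangle $v_1v_2v_3$. For $i=4,\ldots,7$, split the triangle $v_{i-3}v_{i-2}v_{i-1}$ into three around a generic point $v_i$. Then $v_4,v_5,v_6$ are the neighbors of $v_7$, and have valences $6,5,4$. Let $\alpha\equiv r\ge2$ and
\[
d=\left\lfloor\frac12\left(3r+\Bigl\lfloor\frac{r+1}{3}\Bigr\rfloor+\Bigl\lfloor\frac{r+1}{4}\Bigr\rfloor+\Bigl\lfloor\frac{r+1}{5}\Bigr\rfloor\right)\right\rfloor.
\]
We claim that $H_2(\cR/\cJ)_d\ne0$. Put $m=d-r$, and for $u\in\{v_4,v_5,v_6\}$ put
\[
s_u=m-\Bigl\lfloor\frac{r+1}{n_u-1}\Bigr\rfloor\ge0.
\]
The choice of $d$ gives $\sum s_u\le d$. Let $F_{v_7}$ be a general multiple of $\prod L_u^{s_u}$ of degree $d$.

For $s_u\le t<m$ we have $n_u(m-t)\le d-t+1$. So binary forms of degree $d-t$ can interpolate arbitrary data of multiplicity $m-t$ at $n_u$ points. Correcting by multiples of $L_u^t$ for $t=s_u,\ldots,m-1$ in turn, we find $F_u\in\ideal{L_u^{s_u}}_d$ with $F_u-F_{v_7}\in I_{uv_7}^m$ and $F_u\in I_{uw}^m$ for all other neighbors $w$ of $u$. Extended by zero on the boundary, this is an admissible family. Since $s_{v_6}<m$, we have $F_{v_7}\notin I_{v_6v_7}^m$, and the claim follows from Lemma~\ref{lem:Dual}.

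Here $d=2r-1$ for $2\le r\le9$, and $d=\frac{227}{120}r-O(1)$ in general. So the degree from which Schumaker's formula holds for all generic triangulations is $2r$ or $2r+1$ when $4\le r\le9$, and exceeds $1.89r$ for large $r$.
\end{exm}

\begin{remark}
Let $\Delta\subset\R^3$ be a generic triangulation of a $3$-ball. By~\cite[Corollary~9.2]{AssPrimes}, the homological contribution to the Hilbert polynomial of $C^r(\wDelta)$ is
\[
\sum_v\sum_{i\ge0}\dim H_2(\cR/\cJ[\Delta_v,\partial\Delta_v])_i,
\]
where $\Delta_v\subset\R^3$ is the fan at the vertex $v$. The proof of Theorem~\ref{thm:Main} uses only the abstract triangulation and the forms $L_u$, so it applies to every generic simplicial fan whose link is a disk. Hence at each boundary vertex the inner sum stops at $i=2r$. At an interior vertex the fan is complete, and there is no boundary to supply a first marked vertex. We do not know whether the same vanishing holds for all generic complete fans.
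\end{remark}

\end{document}
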